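\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{question}[teo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\newtheorem{ex}[teo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\mean}{\operatorname{mean}}

\title[The denominators of the Fourier transform]{The primes in the denominators of the Fourier transform of an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g$ over a field.
The minimal classes $\theta^k/k!$ and the Fourier transform are integral in cohomology,
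but the cycles that define them have denominators.
We determine which primes cannot be removed from these denominators.
For the Fourier transform they are exactly the primes $p<g$,
and for $\theta^k/k!$ with $k<g$ they are exactly the primes $p\leq k$.
More precisely, on the generic abelian variety with all its torsion points rational,
the class of a cycle of codimension $k$ is divisible by $p^{\min\{v_p(k!),\,g-k\}}$ for every prime $p$.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about algebraic cycles on abelian varieties is proved with the Fourier transform,
and for this reason it is known only with rational coefficients.

To fix the terms, by a \textit{principally polarized abelian variety} over a field $F$ we mean an abelian variety $A$ over $F$
together with a line bundle $L$ that defines a principal polarization.
Put $g=\dim A$ and $\theta=c_1(L)$. The \textit{minimal classes}
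$$\theta_k=\frac{\theta^k}{k!},\qquad 0\leq k\leq g,$$
are integral in the cohomology of $A_{\bar F}$.
Let $m_k(A)$ be the least positive integer $m$ such that $m\theta_k$ is numerically equivalent
to a cycle with integer coefficients \textit{defined over $F$}. It divides $k!$.
The classical cases are the following.
\begin{enumerate}
\item If $k\in\{0,1,g\}$ then $m_k(A)=1$.
\item If $A$ is the Jacobian of a curve with a rational point then $m_k(A)=1$ for all $k$, by Poincar\'e's formula.
\item If $A$ is a complex Prym variety then $m_{g-1}(A)$ divides $2$.
\end{enumerate}
The Fourier transform is the correspondence ${\rm ch}(\mathcal P)$,
where $\mathcal P$ is the Poincar\'e bundle on $A\times A$. By Beauville \cite{Bea} it satisfies
\begin{equation}\label{fourier}
{\rm ch}(\mathcal P)_*\,\theta\equiv(-1)^{g-1}\theta_{g-1}.
\end{equation}
We call a cycle with rational coefficients \textit{integral at $p$} if it is numerically equivalent
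to a cycle defined over $F$ with coefficients in $\Zp$.

\begin{question}\label{question}
For which primes $p$ is the Fourier transform integral at $p$
on every principally polarized abelian variety of dimension $g$, over every field?
For which primes is this true of $\theta_k$?
\end{question}

Several authors have worked on removing denominators.
Moonen and Polishchuk \cite{MP} constructed divided powers for the Pontryagin product
and used them to lift the Fourier transform of a hyperelliptic Jacobian to integral Chow groups, up to a power of $2$.
Beckmann and de Gaay Fortman \cite{BGF} related the integrality of the Fourier transform to that of $\theta_{g-1}$.
In \cite{HHL} Fourier duality on the Chow ring is established after inverting $(2g+1)!$.
For the related problem of divided powers we refer to Kahn \cite{Kah}.

In the other direction, Esnault \cite{Esn} showed that $\theta^g$ need not be divisible by $g!$ modulo rational equivalence.
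Her obstruction disappears modulo numerical equivalence. The following one does not.

\begin{teo}[Engel--de Gaay Fortman--Schreieder, \cite{EGFS}]
Let $A$ be a very general complex principally polarized abelian variety of dimension $g\geq4$.
Then $m_k(A)$ is even for $2\leq k\leq g-1$.
\end{teo}

Engel and Schreieder \cite{ES} applied the same method to larger primes,
and proved that these integers grow at least exponentially with $k$.
Complex abelian varieties, however, do not exhibit all the denominators that occur over other fields.
For $g=3,4,5,6$ and $A$ very general, $m_{g-1}(A)$ divides $1,2,2,6$ respectively,
because $A$ is a Jacobian, a Prym variety, or a Prym--Tyurin variety of exponent $6$ \cite{ADFIO}.
In particular, for $p=2,3,5$ the class $\theta_p$ is integral at $p$ on the very general complex variety of dimension $p+1$.

We answer Question \ref{question} completely.
A single abelian variety in each dimension accounts for all the primes.
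Let $K_g$ be the field of Siegel modular functions of degree $g$ and of all levels,
and let $A_g$ be the generic principally polarized abelian variety over $K_g$.
All the torsion points of $A_g$ are rational.
Working one prime at a time, we obtain the following bound.

\begin{teo}\label{mainlocal}
For every prime $p$ and all $0\leq k\leq g$ we have
$$v_p\bigl(m_k(A_g)\bigr)\geq\min\{v_p(k!),\,g-k\}.$$
\end{teo}

Since $m_k(A_g)$ divides $k!$, equality holds whenever $g\geq k+v_p(k!)$.
Putting the primes together gives our main result.

\begin{teo}\label{mainglobal}
\begin{enumerate}
\item Let $1\leq k<g$. The class $\theta_k$ is integral at $p$ on every principally polarized abelian variety
of dimension $g$ if and only if $p>k$. The primes dividing $m_k(A_g)$ are exactly the primes $p\leq k$.
\item The Fourier transform is integral at $p$ on every principally polarized abelian variety
of dimension $g$ if and only if $p\geq g$.
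\item Set
$$D(g,k)=\prod_{p\ {\rm prime}}p^{\min\{v_p(k!),\,g-k\}}.$$
If $F$ is an extension of $K_g$ of finite degree $d$, then $D(g,k)$ divides $d\cdot m_k(A_{g,F})$.
In particular $m_k(A_g)=k!$ for $g\geq k+v_2(k!)$.
\end{enumerate}
\end{teo}

The negative statements hold a fortiori for rational equivalence.
Thus a Fourier transform on Chow groups that is defined over all fields has to invert every prime $p<g$.
The first values of $D(g,k)$ are listed below.
The entries in bold are equal to $k!$, and hence to $m_k(A_g)$.

\medskip
\begin{center}
\begin{tabular}{c|ccccccc}
$g\backslash k$ & 2 & 3 & 4 & 5 & 6 & 7 & 8\\
\hline
3 & \textbf{2} \\
4 & \textbf{2} & \textbf{6} \\
5 & \textbf{2} & \textbf{6} & 6 \\
6 & \textbf{2} & \textbf{6} & 12 & 30 \\
7 & \textbf{2} & \textbf{6} & \textbf{24} & 60 & 30 \\
8 & \textbf{2} & \textbf{6} & \textbf{24} & \textbf{120} & 180 & 210 \\
9 & \textbf{2} & \textbf{6} & \textbf{24} & \textbf{120} & 360 & 1260 & 210
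\end{tabular}
\end{center}
\medskip

We do not determine the exact exponent of $p$ when $0<g-k<v_p(k!)$.
Nor do we obtain new bounds for the very general complex abelian variety:
by the examples above, Theorem \ref{mainlocal} is false over the algebraic closure of $K_g$.

As in \cite{EGFS}, we degenerate along period matrices of the form $\sum\tau_e\,u_eu_e^{T}$.
There the vectors $u_e$ realize a regular matroid.
Ours are Gale dual to the columns of a linear code over $\mathbb F_p$, and they are not unimodular.
We do not construct a model of the degenerating family.
Instead we pull the cycle back to a product of Tate curves, on which an auxiliary torus acts with fixed points.
The equivariant multiplicities at these points define an integer-valued function.
Its polynomial part has leading coefficient $\pm m/k!$ if the cycle has class $m\theta_k$,
and Lagrange interpolation shows that this coefficient has no $p$ in its denominator.
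Torus quotients of products of Tate curves go back to Hausel and Proudfoot, see \cite{DMS}.
Fixed points on a degenerate elliptic curve were used to obstruct cycles by Benoist and Ottem \cite{BO}, following an idea of Gabber.
The congruences between the multiplicities are those of Goresky, Kottwitz and MacPherson \cite{GKM}.

\section{Notations and preliminaries}

\subsection{The generic abelian variety and known results}
The symbol $\equiv$ stands for numerical equivalence, tested over an algebraic closure of the ground field.
We write $v_p$ for the $p$-adic valuation and $\Zp$ for the localization of $\Z$ at $(p)$.
A function on a lattice is \textit{periodic} if it is invariant under a subgroup of finite index.
It then has a mean value, denoted by $\mean$.

Let $N$ be a positive multiple of $8$.
We denote by $\mathcal X_{g,N}\to\mathcal A_{g,N}$ the universal family over the moduli space
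of complex principally polarized abelian varieties with level $N$ structure.
Both varieties are smooth and quasi-projective.
Analytically $\mathcal A_{g,N}$ is the quotient of the Siegel half-space by the congruence subgroup $\Gamma(N)$,
and the fibre over $\Omega$ is $\C^g/(\Z^g+\Omega\Z^g)$.
We write $[\Omega,z]$ for the points of $\mathcal X_{g,N}$.
The field $K_g$ is the union of the function fields of the $\mathcal A_{g,N}$.
The variety $A_g$ is the generic fibre, extended to $K_g$ and polarized by the divisor of Riemann's theta function.

We need one classical result on theta functions.

\begin{teo}[{\cite[Chapter V]{Igu}, \cite{Mum}}]\label{igusa}
Let $c$ run over the $4^g$ half-integral characteristics. Then
$$\vartheta\colon[\Omega,z]\longmapsto\Bigl(\bigl(\vartheta[c](0,\Omega)\bigr)_c,\ \bigl(\vartheta[c](2z,\Omega)\bigr)_c\Bigr)$$
is a morphism of algebraic varieties $\mathcal X_{g,N}\to\mathbb P^{4^g-1}\times\mathbb P^{4^g-1}$ with finite fibres.
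\end{teo}

\begin{oss}\label{fibreclass}
A cycle of codimension $k$ on $A_g$ comes from a cycle on some $\mathcal X_{g,N}$.
The restriction of its cohomology class to a fibre is invariant under $\Gamma(N)$, which is Zariski dense in ${\rm Sp}_{2g}$.
So it is a rational multiple of $\theta_k$, and even an integer multiple, because $\theta_k$ is indivisible.
We call this restriction the \textit{fibre class} of the cycle.
Thus $m_k(A_g)$ generates the group of the integers $m$ such that $m\theta_k$ is a fibre class for some $N$.
\end{oss}

\begin{lem}\label{special}
Let $1\leq k<g$. Then $m_k(A_{g-1})$ and $m_{k-1}(A_{g-1})$ divide $m_k(A_g)$.
\end{lem}
\begin{proof}
A complex elliptic curve $C$ with a level $N$ structure gives a morphism of smooth varieties
$\mathcal X_{g-1,N}\times C\to\mathcal X_{g,N}$.
A cycle with fibre class $m\theta_k$ pulls back to a cycle class whose restriction to the fibres is
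$$m\,\theta_k\times[C]+m\,\theta_{k-1}\times[{\rm pt}].$$
Restricting to $\mathcal X_{g-1,N}\times\{0\}$ we get the fibre class $m\theta_k$.
Pushing forward to $\mathcal X_{g-1,N}$ we get $m\theta_{k-1}$.
\end{proof}

\subsection{A result on finite differences}
From now on $p$ is a fixed prime.

\begin{defi}\label{config}
Let $k\geq1$ and $r\geq2$ be integers with $p^r>k$.
A \textit{$k$-configuration} in $\Z^r$ is a family $(\ell_e)_{e\in E}$ of $n>k$ vectors such that
\begin{enumerate}
\item[(a)] the $\ell_e$ generate $\Z^r$;
\item[(b)] any $r$ of them are linearly independent over $\Q$;
\item[(c)] any $n-k$ of them span $\mathbb F_p^r$.
\end{enumerate}
\end{defi}

Condition (c) says that the $\ell_e$ are the columns of a linear code of minimum distance greater than $k$.
It implies $k\leq n-r$.

\begin{lem}\label{code}
If $k=p^j$ with $j\geq1$, there is a $k$-configuration with $n-r=k+v_p(k!)$.
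\end{lem}
\begin{proof}
Take $r=j+1$. In $\mathbb F_p^r$ consider the standard basis, followed by one non-zero vector on each line.
A hyperplane misses at least one vector of the basis and exactly $p^{r-1}=k$ of the lines. This gives (c).
Lift the basis to the standard basis of $\Z^r$, which gives (a).
A coset of $p\Z^r$ is not contained in finitely many hyperplanes,
so the remaining vectors can be lifted one after the other in such a way that (b) holds.
Finally $n-r=p^j+(p^{j-1}+\dots+1)=k+v_p(k!)$.
\end{proof}

Let $S=\Zp[w_1,\dots,w_r]$ and let $S_k$ be its part of degree $k$.
We identify $\lambda\in\Z^r$ with the linear form $\lambda\cdot w\in S_1$.

\begin{defi}
Let $(\ell_e)_{e\in E}$ be pairwise linearly independent vectors of $\Z^r$.
For a function $\Phi$ on $\Z^r$ and for $K\subseteq E$ we set
$$\Delta_e\Phi(\lambda)=\Phi(\lambda+\ell_e)-\Phi(\lambda),\qquad
\Delta_K=\prod_{e\in K}\Delta_e,\qquad \ell^K=\prod_{e\in K}\ell_e\in S.$$
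A function $\Phi\colon\Z^r\to S_k$ is \textit{admissible} if $\Delta_e\Phi(\lambda)$
is divisible by $\ell_e$ in $S\otimes\Q$ for all $e$ and $\lambda$.
\end{defi}

The operators $\Delta_e$ commute and the forms $\ell_e$ are pairwise coprime in $S\otimes\Q$.
So for $\Phi$ admissible we can define
$$D_K\Phi=\frac{\Delta_K\Phi}{\ell^K}\colon\ \Z^r\longrightarrow S_{k-|K|}\otimes\Q.$$
This function is zero for $|K|>k$, and
\begin{equation}\label{recursion}
\Delta_eD_K\Phi=\ell_e\,D_{K\cup\{e\}}\Phi\qquad\text{for }e\notin K.
\end{equation}
For $|K|=k$ it takes values in $\Q$ and is invariant under the $\ell_e$ with $e\notin K$.
It is therefore periodic if these vectors span $\Q^r$.

\begin{prop}\label{differences}
Let $(\ell_e)_{e\in E}$ be a $k$-configuration and let $\Phi\colon\Z^r\to S_k$ be admissible.
Then for $|K|=k$ the number $\mean D_K\Phi$ does not depend on $K$, and it belongs to $k!\,\Zp$.
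\end{prop}
\begin{proof}
\textsl{Step 1: the polynomial part of $\Phi$.}
By (c) there is an integer $M$ prime to $p$ such that, whenever $|K|\leq k$,
the group generated by the $\ell_e$ with $e\notin K$ contains $M\Z^r$.
Call a function on $\Z^r$ \textit{quasi-polynomial} if it agrees with a polynomial on each coset of $M\Z^r$.
This property is preserved by translations.

We show by descending induction on $|K|$ that $\Psi=D_K\Phi$ is quasi-polynomial.
For $|K|>k$ it is zero. For $|K|\leq k$, the inductive hypothesis and (\ref{recursion}) show that
$\Psi(\lambda+v)-\Psi(\lambda)$ is quasi-polynomial for $v=\ell_e$ with $e\notin K$, and hence for all $v\in M\Z^r$.
On a coset of $M\Z^r$ the $r$ partial differences of $\Psi$ are then polynomials, and so $\Psi$ is a polynomial there.

For a quasi-polynomial function $\Psi$, let $\overline\Psi$ be the average of the $M^r$ polynomials that represent it.
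This operation commutes with translations, and it sends an $M\Z^r$-periodic function to its mean value. Hence
\begin{equation}\label{average}
\Delta_K\overline\Phi=\ell^K\cdot\overline{D_K\Phi}.
\end{equation}
Every coset of $M\Z^r$ is $p$-adically dense in $\Z^r$.
So each of the polynomials representing $\Phi$ maps the whole of $\Z^r$ into $S_k$.
Since $M$ is prime to $p$, we obtain
\begin{equation}\label{integral}
\overline\Phi(\Z^r)\subseteq S_k.
\end{equation}

\textsl{Step 2: there are forms $c_j\in S_{k-j}\otimes\Q$ such that}
\begin{equation}\label{shape}
\overline\Phi(\lambda)=\sum_{j=0}^kc_j\,(\lambda\cdot w)^j.
\end{equation}
We regard $\overline\Phi$ as a polynomial in $\lambda$ and $w$.
For $J\subseteq E$ with $|J|=r-1$, let $w_J\neq0$ be a common zero of the $\ell_e$ with $e\in J$.
By (b), the form $\ell^{E\setminus J}$ is non-zero at $w_{J'}$ if and only if $J=J'$.
These forms have degree $n-r+1$, and their number $\binom n{r-1}$ is the dimension of $S_{n-r+1}\otimes\Q$.
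So a form of degree $n-r+1$ that vanishes at all the $w_J$ is zero.
Multiplying by a power of $w_1$, we see that the same holds in lower degrees.

By (\ref{average}), the polynomial $\overline\Phi(\,\cdot\,,w_J)$ is invariant under translation by $\ell_e$ for $e\in J$.
These vectors span the hyperplane $\lambda\cdot w_J=0$, so its gradient is everywhere proportional to $w_J$.
Thus the expressions
$$w_a\frac{\partial\overline\Phi}{\partial\lambda_b}-w_b\frac{\partial\overline\Phi}{\partial\lambda_a}$$
vanish at every $w_J$. Their degree in $w$ is $k+1\leq n-r+1$, so they vanish identically.
It follows that for every $w\neq 0$ the function $\overline\Phi(\,\cdot\,,w)$ is a polynomial $\sum_jc_j(w)(\lambda\cdot w)^j$.
The coefficients of $\lambda_1^j$ and $\lambda_2^j$ in $\overline\Phi$ are $c_jw_1^j$ and $c_jw_2^j$,
and both are forms of degree $k$.
Hence $c_j$ is a form of degree $k-j$, and it is zero for $j>k$.

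\textsl{Step 3: the leading coefficient.}
The coefficient $c_k$ is a rational number.
For $|K|=k$, formula (\ref{shape}) gives $\Delta_K\overline\Phi=k!\,c_k\,\ell^K$. By (\ref{average}) we get
$$\mean D_K\Phi=k!\,c_k.$$
Since $p^r>k$, we can choose vectors $\lambda^{(0)},\dots,\lambda^{(k)}\in\Z^r$ that are distinct modulo $p$.
Lagrange interpolation over the field $\Q(w)$ gives
$$c_k=\sum_{a=0}^k\frac{\overline\Phi(\lambda^{(a)})}{\prod_{b\neq a}(\lambda^{(a)}-\lambda^{(b)})\cdot w}.$$
The numerators lie in $S$ by (\ref{integral}), and the denominators lie outside the prime ideal $pS$.
So $c_k\in S_{pS}\cap\Q=\Zp$.
\end{proof}

We will use several configurations at once.

\begin{defi}\label{sum}
For $b=1,\dots,s$ let $(\ell_e)_{e\in E_b}$ be a $k_b$-configuration of $n_b$ vectors in $\Z^{r_b}$.
Their \textit{sum} is the family $(\ell_e)_{e\in E}$ in $\Z^r=\bigoplus\Z^{r_b}$, where $E=\bigsqcup E_b$.
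We put $k=\sum k_b$. A subset $K\subseteq E$ is \textit{balanced} if $|K\cap E_b|=k_b$ for all $b$.
\end{defi}

\begin{cor}\label{product}
Let $\Phi\colon\Z^r\to S_k$ be admissible for a sum of configurations.
Then for $K$ balanced the number $\mean D_K\Phi$ does not depend on $K$, and it belongs to $k_1!\cdots k_s!\,\Zp$.
\end{cor}
\begin{proof}
The ring $S$ is graded by the degrees in the $s$ groups of variables, and each $\ell_e$ is homogeneous for this grading.
For $K$ balanced, $\ell^K$ has degree $(k_1,\dots,k_s)$.
So we may replace $\Phi$ by its component of this degree, which is again admissible.

We argue by induction on $s$, the case $s=1$ being Proposition \ref{differences}.
Write $\lambda=(\lambda',\lambda'')$ and $w=(w',w'')$, where $\lambda'$ and $w'$ belong to the first group.
Fix $\lambda''$ and apply Proposition \ref{differences} to the coefficient in $\Phi$ of each monomial in $w''$. We find that
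$$\Psi(\lambda'')=\frac1{k_1!}\,\mean_{\lambda'}\,D_{K\cap E_1}\Phi(\lambda',\lambda'')$$
is a form in $w''$ with coefficients in $\Zp$ that does not depend on $K\cap E_1$.
This construction is linear in $\Phi$. It commutes with translations of $\lambda''$
and with restriction to the hyperplanes $\ell_e=0$ for $e\notin E_1$.
So $\Psi$ is admissible for the sum of the other $s-1$ configurations.
We conclude because $\mean D_K\Phi=k_1!\,\mean D_{K\setminus E_1}\Psi$.
\end{proof}

\section{Local results}

Throughout this section we keep the prime $p$ fixed, and we fix a sum of configurations as in Definition \ref{sum}.
Our aim is to attach an admissible function to a cycle and to deduce the following statement.

\begin{teo}\label{blocks}
Let $g=\sum(n_b-r_b)$ and $k=\sum k_b$. Then
$$m_k(A_g)\in k_1!\cdots k_s!\,\Zp.$$
\end{teo}

We first recall the unrolled Tate curve. It is the smooth complex surface $\mathcal T$ that contains
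$$\mathcal T^*=\{(t,x)\in(\C^*)^2\mid |t|<1\}$$
and is covered by the charts $\{(a_i,b_i)\in\C^2\mid |a_ib_i|<1\}$, $i\in\Z$, where
$$a_i=x\,t^{-i},\qquad b_i=t^{i+1}x^{-1}.$$
Let $P_i$ be the origin of the $i$-th chart.
The fibre $\mathcal T_0=\{t=0\}$ is an infinite chain of projective lines $C_i$, and $C_i$ joins $P_i$ to $P_{i+1}$.
The action of $\C^*$ on the coordinate $x$ extends to $\mathcal T$.
It fixes the points $P_i$, and its weights on the tangent lines of $C_i$ are $-1$ at $P_i$ and $+1$ at $P_{i+1}$.
The map $\sigma(t,x)=(t,tx)$ also extends, and it sends $P_i$ to $P_{i+1}$.
It generates a free and properly discontinuous action of $\Z$.
The quotient $\mathcal T/\sigma$ is an elliptic fibration over the disc whose central fibre has one node.

Put $W=\mathcal T^E$ and $W^*=(\mathcal T^*)^E$.
The torus $G={\rm Hom}(\Z^r,\C^*)$ acts on the $e$-th factor through the character $\ell_e$. Let
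$$\Lambda=\Bigl\{\nu\in\Z^E\ \Big|\ \sum_e\nu_e\ell_e=0\Bigr\}.$$
By (a) we have $\Z^E/\Lambda=\Z^r$.
So $\Lambda$ is a direct summand of $\Z^E$ of rank $g$, and it is the sum of the lattices $\Lambda_b=\Lambda\cap\Z^{E_b}$.
Choose a basis $\nu_1,\dots,\nu_g$ of $\Lambda$ that is a union of bases of the $\Lambda_b$.
Choose also $\beta_1,\dots,\beta_g\in\Z^E$ with $\beta_h\cdot\nu_j=\delta_{hj}$,
such that $\beta_j$ lies in the same summand $\Z^{E_b}$ as $\nu_j$.

Write $t_e=\exp(2\pi\sqrt{-1}\,\tau_e)$ and $x_e=\exp(2\pi\sqrt{-1}\,\zeta_e)$, and set
$$\Omega_{hj}=N\sum_e\tau_e\,\nu_{he}\,\nu_{je},\qquad z_j=\sum_e\nu_{je}\,\zeta_e.$$
The imaginary part of $\Omega$ is positive definite.
A different choice of logarithms changes $\Omega$ by $N$ times an integral symmetric matrix and $z$ by an integral vector.
We thus have a holomorphic map
$$f\colon W^*\longrightarrow X:=\mathcal X_{g,N},\qquad (t,x)\longmapsto[\Omega,z].$$
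It is invariant under $G$, because the monomials $x^{\nu_j}$ are.
It is also invariant under the subgroup $N\Lambda$ of $\Z^E$, acting through the powers of $\sigma$,
because $N\nu_j$ adds the $j$-th column of $\Omega$ to $z$.
We set $V=W/N\Lambda$ and $V^*=W^*/N\Lambda$, and we denote again by $f$ the induced map $V^*\to X$.

\begin{lem}\label{extension}
Let $\eta\in H^{2k}(X,\Z)$ be the class of an algebraic cycle.
Then there is an equivariant class $\xi\in H^{2k}_G(V,\Z)$ whose image in $H^{2k}(V^*,\Z)$ is $f^*\eta$.
\end{lem}
\begin{proof}
Let $\bar X$ be a smooth projective compactification of $X$ to which the morphism $\vartheta$ of Theorem \ref{igusa} extends.
The closure of the cycle gives an extension $\bar\eta\in H^{2k}(\bar X,\Z)$ of $\eta$.
We claim that the closure $\Gamma$ of the graph of $f$ in $W\times\bar X$ is an analytic subset.

The pull-back of $\vartheta[c](2z,\Omega)$ to $W^*$ is a series
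$$\sum_\nu\varepsilon_\nu\prod_e t_e^{N\nu_e^2/2}\,x_e^{2\nu_e},$$
where $\nu$ runs over a coset of $\Lambda$ in $\frac12\Lambda$ and the $\varepsilon_\nu$ are roots of unity.
The exponents are integers because $8$ divides $N$.
If we use the $i$-th chart in the $e$-th factor, the exponents of $a_i$ and $b_i$ are
$$N\nu_e^2/2+2(i+1)\nu_e\qquad\text{and}\qquad N\nu_e^2/2+2i\,\nu_e.$$
They are bounded below and have the same quadratic term, and $|a_ib_i|<1$.
So, after multiplication by a monomial, the series converges locally uniformly on any product of charts.
The same holds for $\vartheta[c](0,\Omega)$.
Hence $\vartheta\circ f$ extends to a meromorphic map on $W$, that is, the closure of its graph is analytic.

Let $H\subseteq W\times\bar X$ be the inverse image of this closure.
By Theorem \ref{igusa}, the set $H\cap(W^*\times X)$ has finite fibres over $W^*$.
The graph of $f$ is a closed connected submanifold of $W^*\times X$ of dimension $\dim W$, contained in this set.
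So it is one of its irreducible components.
Since $W^*\times X$ is the complement of an analytic subset, $\Gamma$ is an irreducible component of $H$.
This proves the claim.

The set $\Gamma$ is invariant under $G$ and $N\Lambda$, both acting trivially on $\bar X$.
Its image in $V\times\bar X$ has therefore a $G$-equivariant fundamental class $[\Gamma]$ with integer coefficients.
As usual, this class is defined by replacing $V$ with the complex manifold $(V\times(\C^h\setminus\{0\})^r)/G$ for $h$ large.
The projection ${\rm pr}_1\colon V\times\bar X\to V$ is proper, and we set
$$\xi={\rm pr}_{1*}\bigl([\Gamma]\smile{\rm pr}_2^*\,\bar\eta\bigr).$$
Over $V^*$ the set $\Gamma$ is the graph of $f$, so $\xi$ restricts to $f^*\eta$.
\end{proof}

We identify $H^*_G({\rm pt},\Z)$ with $\Z[w_1,\dots,w_r]\subseteq S$.
For $i\in\Z^E$ let $\varphi(i)\in S_k$ be the restriction of $\xi$ to the image in $V$ of the fixed point $(P_{i_e})_{e\in E}$.
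The function $\varphi$ is invariant under $N\Lambda$. For $K\subseteq E$ put
$$C_{K,i}=\prod_{e\in K}C_{i_e}\times\prod_{e\notin K}\{P_{i_e}\}\cong(\mathbb P^1)^K.$$
The localization formula \cite{AB} on this variety reads
\begin{equation}\label{localization}
\sum_{J\subseteq K}(-1)^{|K\setminus J|}\,\varphi(i+\mathbf 1_J)=\ell^K\int_{C_{K,i}}\xi,
\end{equation}
where $\mathbf 1_J\in\Z^E$ is the indicator vector of $J$.
For $|K|=k$ the integral is the ordinary degree of $\xi$ on $C_{K,i}$, an integer that we denote by $d_K(i)$.
Since $\mathcal T$ is connected, it depends only on the $i_e$ with $e\in K$.
So $d_K$ is a function on $\Z^K/N\Lambda_K$, where $\Lambda_K$ is the projection of $\Lambda$ to $\Z^K$.
For $K$ balanced this group is finite, because $\Z^K/\Lambda_K$ is the quotient of $\Z^r$ by the $\ell_e$ with $e\notin K$.

\begin{lem}\label{admissible}
The formula $\Phi(\sum_e i_e\ell_e)=\varphi(Ni)$ defines an admissible function $\Phi\colon\Z^r\to S_k$.
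For $K$ balanced we have
$$\mean D_K\Phi=N^k\mean d_K.$$
\end{lem}
\begin{proof}
The function is well defined because $\Z^r=\Z^E/\Lambda$ and $\varphi$ is invariant under $N\Lambda$.
Add the identities (\ref{localization}) over the points $Ni+h$, where $h$ runs over $\{0,\dots,N-1\}^K\subseteq\Z^E$.
The left side telescopes, and we get
$$\Delta_K\Phi\Bigl(\sum_ei_e\ell_e\Bigr)=\ell^K\sum_h\int_{C_{K,Ni+h}}\xi.$$
For $|K|=1$ this says that $\Phi$ is admissible.
For $K$ balanced it says that the values of $D_K\Phi$ are the sums of $d_K$ over the cubes of side $N$ that tile $\Z^K$.
\end{proof}

It remains to recover the class of the cycle from the degrees $d_K$.
Choose a set $I\subseteq\{1,\dots,g\}$ such that, for each $b$, exactly $k_b$ of the $\nu_j$ with $j\in I$ lie in $\Lambda_b$.
This is possible because $k_b\leq n_b-r_b$.
For $|K|=k$ let $\nu_K$ and $\beta_K$ be the minors with rows $I$ and columns $K$ of the matrices $(\nu_{je})$ and $(\beta_{je})$.
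They vanish unless $K$ is balanced, and the Cauchy--Binet formula gives
\begin{equation}\label{binet}
\sum_K\nu_K\beta_K=\det(\beta_h\cdot\nu_j)_{h,j\in I}=1.
\end{equation}

\begin{lem}\label{degree}
If the restriction of $\eta$ to the fibres is $m\theta_k$, then
$$\pm m=N^k\sum_{K\ {\rm balanced}}\nu_K\,\beta_K\,\mean d_K.$$
\end{lem}
\begin{proof}
Fix the $\tau_e$ and write $\zeta_e=\rho_e\tau_e+\alpha_e$ with $\rho_e$ and $\alpha_e$ real.
This identifies a fibre of $V^*$ over the punctured polydisc with $(\R^E/N\Lambda)\times(\R/\Z)^E$.
Let $T_1$ be the $k$-dimensional torus spanned in the first factor by the $N\nu_j$ with $j\in I$.
Let $T_2$ be the one spanned in the second factor by the $\beta_j$ with $j\in I$.
The map $f$ sends $T_1\times T_2$ isomorphically onto the subtorus of $\C^g/(\Z^g+\Omega\Z^g)$
spanned by the columns with index in $I$ of $\Omega$ and of the identity matrix.
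These are $k$ pairs of a symplectic basis, so $\theta_k$ has degree $\pm1$ on this subtorus. Hence
$$\int_{T_1\times T_2}\xi=\pm m.$$

We now compute the same number on the central fibre.
The inclusion of a smooth fibre in $\mathcal T/\sigma$ is homotopic to the map onto the nodal fibre that collapses a vanishing circle.
Lifting the homotopy, we see that the inclusion $\R\times(\R/\Z)\to\mathcal T$ is $\sigma$-equivariantly homotopic to a map
$$\kappa\colon\R\times(\R/\Z)\longrightarrow\mathcal T_0$$
that collapses the circle $\rho=i$ to $P_i$ and maps the open cylinder $i<\rho<i+1$
homeomorphically onto $C_i\setminus\{P_i,P_{i+1}\}$.
We give $\R$ and $\R/\Z$ their cell structures with vertices at the integers, and we give $\mathcal T_0$ the quotient structure.
Then the inclusion of our fibre in $V$ is homotopic to the cellular map
$$\kappa^E\colon(\R^E/N\Lambda)\times(\R/\Z)^E\longrightarrow\mathcal T_0^E/N\Lambda.$$

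Represent $[T_1]$ by a cellular cycle $\sum a_{K,i}\,\square_{K,i}$,
where $|K|=k$ and $\square_{K,i}$ is the unit cube at $i$ in the directions $K$.
The class $[T_2]$ is represented by $\sum_{K'}\beta_{K'}\,(\R/\Z)^{K'}$.
If $K'\neq K$, then $\kappa^E$ collapses one circle of the cell $\square_{K,i}\times(\R/\Z)^{K'}$,
and so it sends this cell to the zero chain.
If $K'=K$, it sends the cell to $\pm[C_{K,i}]$, with a sign that depends only on $k$. Therefore
$$\pm m=\sum_{K\ {\rm balanced}}\beta_K\sum_ia_{K,i}\,d_K(i).$$

Fix $K$ balanced and project the cycle $\sum a_{K',i}\,\square_{K',i}$ to the compact $k$-dimensional torus $\R^K/N\Lambda_K$.
Only the terms with $K'=K$ survive.
The result is a multiple of the fundamental cycle, so all the cubes of this torus occur in it with the same coefficient. Thus
$$\sum_ia_{K,i}\,d_K(i)=\mean d_K\cdot\sum_ia_{K,i}.$$
Finally, $\sum_ia_{K,i}$ is the integral over $T_1$ of the closed form $\bigwedge_{e\in K}d\rho_e$, and this is $N^k\nu_K$.
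\end{proof}

\begin{proof}[Proof of Theorem \ref{blocks}]
By Remark \ref{fibreclass}, for some $N$ there is a cycle on $\mathcal X_{g,N}$ with fibre class $m\theta_k$, where $m=m_k(A_g)$.
Lemmas \ref{extension} and \ref{admissible} attach to it an admissible function $\Phi$.
By Corollary \ref{product}, the number
$$\delta=\mean D_K\Phi=N^k\mean d_K$$
is the same for all balanced $K$, and it lies in $k_1!\cdots k_s!\,\Zp$.
Lemma \ref{degree} and (\ref{binet}) give $m=\pm\delta$.
\end{proof}

The local bound now follows from a suitable choice of the integers $k_b$.

\begin{proof}[Proof of Theorem \ref{mainlocal}]
Let $a=\min\{v_p(k!),\,g-k\}$. We may assume $a>0$.
We first write $k$ as a sum of powers $q$ of $p$ such that $\sum v_p(q!)=a$.
The expansion of $k$ in base $p$ gives a decomposition with $\sum v_p(q!)=v_p(k!)$, by Legendre's formula.
If we replace a term $p^j$ with $j\geq1$ by $p$ terms equal to $p^{j-1}$, this sum decreases by exactly one.
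So after finitely many steps it is equal to $a$.

Discard the terms equal to $1$, call the remaining ones $k_1,\dots,k_s$, and put $k'=\sum k_b\leq k$.
By Lemma \ref{code} there are $k_b$-configurations with $\sum(n_b-r_b)=k'+a$.
Theorem \ref{blocks} shows that $p^a$ divides $m_{k'}(A_{k'+a})$.
Since $k'\leq k$ and $a\leq g-k$, repeated use of Lemma \ref{special} shows that $m_{k'}(A_{k'+a})$ divides $m_k(A_g)$.
\end{proof}

\begin{ex}
For $k=p$ the configuration of Lemma \ref{code} consists of $p+3$ vectors in $\Z^2$,
and Theorem \ref{blocks} says that $p$ divides $m_p(A_{p+1})$.
The dimension $p+1$ cannot be lowered, since in dimension $p$ the class $\theta_p$ is the class of a point.

For $p=2$ one can take the vectors
$$(1,0),\quad(0,1),\quad(1,1),\quad(1,2),\quad(2,1),$$
and one finds $m_2(A_3)=2$.
This agrees with the fact that $A_3$ becomes a Jacobian over a quadratic extension of $K_3$,
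whose Galois group exchanges the curve with its image under $-1$, up to translation.
\end{ex}

\section{Global results}

\begin{proof}[Proof of Theorem \ref{mainglobal} (1)]
If $p>k$, then $\theta^k/k!$ is itself a cycle with coefficients in $\Zp$.
If $p\leq k<g$, then $v_p(k!)$ and $g-k$ are both positive.
By Theorem \ref{mainlocal} the prime $p$ divides $m_k(A_g)$, which means that $\theta_k$ is not integral at $p$ on $A_g$.
\end{proof}

For the Fourier transform we use the following lemma.
It is due to Beckmann and de Gaay Fortman \cite{BGF} and rests on the divided powers of \cite{MP}.
We recall the argument in the form that we need.

\begin{lem}\label{BGF}
Let $A$ be a principally polarized abelian variety of dimension $g$ over a field $F$.
The Fourier transform of $A$ is integral at $p$ if and only if $\theta_{g-1}$ is.
\end{lem}
\begin{proof}
One implication follows from (\ref{fourier}).
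For the other one, let $\gamma$ be a one-cycle over $F$ with coefficients in $\Zp$ such that $\gamma\equiv\theta_{g-1}$.
Let $\iota_1,\iota_2\colon A\to A\times A$ be the inclusions of the factors, let $\iota$ be the diagonal, and set
$$\varrho=\iota_*\gamma-\iota_{1*}\gamma-\iota_{2*}\gamma.$$
Denoting the Pontryagin product by $*$, we claim that
\begin{equation}\label{pontryagin}
\frac{c_1(\mathcal P)^{2g-j}}{(2g-j)!}\equiv\pm\frac{\varrho^{*j}}{j!},\qquad 0\leq j\leq 2g.
\end{equation}
To check this we may replace $\gamma$ by $\theta_{g-1}$ and work in the \'etale cohomology of $(A\times A)_{\bar F}$.
Let $x_h$ and $y_h$ be the two pull-backs of a symplectic basis of $H^1(A_{\bar F})$. Up to sign we have
$$c_1(\mathcal P)=\sum_{h=1}^g(x_{2h-1}y_{2h}+y_{2h-1}x_{2h}),$$
and the homology class of $\varrho$ is given by the same expression in the dual basis.
The Pontryagin product is the exterior product on homology.
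So both sides of (\ref{pontryagin}) are, up to sign and Poincar\'e duality,
the sum of all the products of $j$ distinct terms among the $2g$ terms of $\varrho$. This proves the claim.

For a curve $C\subseteq A\times A$ over $F$, the sum map $C^j\to A\times A$ factors through the symmetric power of $C$.
So $C^{*j}/j!$ is a cycle over $F$ with integer coefficients.
If $\varrho=\sum a_hC_h$, then
$$\frac{\varrho^{*j}}{j!}=\sum_{j_1+j_2+\dots=j}a_1^{j_1}a_2^{j_2}\cdots\,\frac{C_1^{*j_1}}{j_1!}*\frac{C_2^{*j_2}}{j_2!}*\cdots$$
has coefficients in $\Zp$. By (\ref{pontryagin}), ${\rm ch}(\mathcal P)$ is integral at $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainglobal} (2)]
If $p\geq g$, then $(g-1)!$ is invertible in $\Zp$, and $\theta_{g-1}$ is always integral at $p$.
If $p<g$, then by part (1) it is not integral at $p$ on $A_g$.
In both cases Lemma \ref{BGF} gives the statement.
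\end{proof}

\begin{proof}[Proof of Theorem \ref{mainglobal} (3)]
Let $Y$ be a cycle on $A_{g,F}$ with $Y\equiv m\theta_k$.
Over an algebraic closure, its push-forward to $A_g$ is the sum of the $d$ conjugates of $Y$.
Each of them is numerically equivalent to $m\theta_k$, because $\theta$ is defined over $K_g$.
So $m_k(A_g)$ divides $dm$, and by Theorem \ref{mainlocal} so does $D(g,k)$.

If $g-k\geq v_2(k!)$, then $g-k\geq v_p(k!)$ for every prime $p$.
Then $D(g,k)=k!$, and since $m_k(A_g)$ divides $k!$ the two integers are equal.
\end{proof}

\end{document}
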